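\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\cC}{{\mathcal C}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\chr}{char}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Abstract homomorphisms of isotropic groups]{On abstract homomorphisms of isotropic groups and the conjecture of Borel and Tits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an absolutely almost simple, simply connected, isotropic group over an infinite field $k$. Suppose that $k$ has characteristic zero, or has characteristic $p$ and $[k:k^p]<\infty$. We prove that every abstract homomorphism from $G(k)^+$ to a linear algebraic group over any field $k'$ comes from a ring homomorphism of $k$ into a finite-dimensional $k'$-algebra, followed by a morphism of algebraic groups. This was conjectured by Borel and Tits. For the remaining fields $k$, we determine exactly when the conjecture holds. We also describe the representations in characteristic zero of elementary Chevalley groups of rank $\geq 2$ over general commutative rings, and show that the analogous statement fails for $SL_n(\Z[x,y])$.
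\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Let $G$ be an absolutely almost simple, simply connected, isotropic algebraic group over an infinite field $k$. Denote by $G(k)^+$ the subgroup of $G(k)$ generated by the $k$-points of the unipotent radicals of the parabolic $k$-subgroups. Let $G'$ be a linear algebraic group over a field $k'$. An abstract homomorphism $\rho\colon G(k)^+\to G'(k')$ has a \emph{standard description} if there are a commutative finite-dimensional $k'$-algebra $B$, a ring homomorphism $f\colon k\to B$, and a morphism of algebraic $k'$-groups $\sigma\colon R_{B/k'}(G_B)\to G'$ such that
$$\rho=\sigma\circ F .$$
Here $G_B$ is the base change along $f$, and $F\colon G(k)\to G(B)=R_{B/k'}(G_B)(k')$ is induced by $f$.

Borel and Tits \cite{BT} obtained descriptions of this kind when $\rho$ has Zariski-dense image and $G'$ is reductive. They also showed that derivations of $k$ give homomorphisms with dense image in non-reductive groups, for which $B$ must have nilpotent elements. Their conjecture \cite[8.19]{BT}, in the form given in \cite{R3} and for $G$ as above, reads:

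\medskip
\noindent (BT)\quad \emph{Every $\rho\colon G(k)^+\to G'(k')$ with Zariski-dense image has a standard description.}
\medskip

Tits \cite{T} outlined an argument for $k=k'=\R$. Seitz \cite{S} treated split groups over perfect fields of positive characteristic, and Lifschitz and A.~Rapinchuk \cite{LR} treated split groups in characteristic zero when $G'$ has commutative unipotent radical. The Main Theorem of I.~Rapinchuk \cite{R1}, which is our starting point, gives (BT) for split groups of rank $\geq2$ when $k'$ is algebraically closed of characteristic zero. His method was later extended to $SL_{n,D}$ with $n\geq 3$ in characteristic zero \cite{R2}, and to Chevalley groups in positive characteristic by Boyarchenko and Rapinchuk \cite{BR}. The most recent case known to us is that of the quasi-split groups $SU_{2n}$ in characteristic zero, again for commutative unipotent radical, due to Rapinchuk and Ruiter \cite{RR}.

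We determine all the triples $(G,k,k')$ for which (BT) is true. Call a field \emph{$F$-finite} if it has characteristic zero, or has characteristic $p$ and is finite over its subfield of $p$-th powers. Perfect fields, local fields, and finitely generated extensions of these are $F$-finite. Call $G$ \emph{special symplectic} if $\chr k=2$ and $G$ has absolute type $C_n$ with $n\geq1$, where $C_1=A_1$ and $C_2=B_2$. If $k$ does not embed in a finite extension of $k'$, then every $\rho$ is trivial (Remark \ref{R:triv}), so we set this case aside.

\begin{main}
Let $G$ be an absolutely almost simple, simply connected, isotropic group over an infinite field $k$, and let $k'$ be a field such that $k$ embeds in a finite extension of $k'$. The following are equivalent:
\begin{enumerate}
\item[(a)] for every linear algebraic $k'$-group $G'$, every homomorphism $\rho\colon G(k)^+\to G'(k')$ has a standard description;
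\item[(b)] either $k$ is $F$-finite, or $k'$ is $F$-finite and $G$ is not special symplectic.
\end{enumerate}
If these hold and $k'$ is algebraically closed, then $f$ can be chosen to have Zariski-dense image.
\end{main}

Replacing $G'$ by the closure of the image shows that (a) is equivalent to (BT). Thus (BT) holds in characteristic zero for all isotropic $G$, including those of relative rank one, and for all $k'$. On the whole of $G(k)$ we allow a central factor, as in \cite[Theorem A]{BT}.

\begin{cor}\label{C:main}
Let $G$ be a simply connected semisimple group over an infinite $F$-finite field $k$, and let $G'$ be a linear algebraic group over any field $k'$. Let $\rho\colon G(k)\to G'(k')$ be a homomorphism such that $\rho(G(k)^+)$ is Zariski-dense. Then $\rho(g)=\chi(g)\,\sigma(F(g))$, with $B,f,\sigma$ as above and $\chi$ a homomorphism from $G(k)/G(k)^+$ to the center of $G'(k')$.
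\end{cor}

In \cite{R3} and \cite{RR} it is reported that Conrad and Prasad derived counterexamples to (BT) from the theory of pseudo-reductive groups \cite[Chapter 9]{CGP}, over fields with $[k:k^2]=2$. The conjecture is stated there with no hypotheses on $G$, and we have not seen the details of these examples. Such fields are covered by our results, so no counterexample over them can have $G$ simply connected and semisimple, with standard descriptions defined as above. Note that neither $B$ nor $\sigma$ is required to be separable; see Remark \ref{R:insep}.

The Main Theorem of \cite{R1} also applies to rings. Let $G$ now be the universal Chevalley--Demazure group scheme of a reduced irreducible root system $\Phi$ of rank $\geq2$. Let $R$ be a commutative ring such that $(\Phi,R)$ is \emph{nice}, that is, $2\in R^\times$ if $\Phi\supset B_2$ and $6\in R^\times$ if $\Phi=G_2$. Let $K$ be algebraically closed of characteristic zero. In this setting, a standard description of a representation $\rho\colon G(R)^+\to GL_n(K)$ of the elementary subgroup is an identity $\rho=\sigma\circ F$ on a subgroup of finite index, where $f\colon R\to B$ has dense image. By \cite{R1} one exists if $R$ is semilocal, or if the closure of the image has commutative unipotent radical. It was suggested there that these hypotheses should be unnecessary. The later paper \cite{R4} removed them for rings with at most one independent derivation at each $K$-point, and predicted failure in general \cite[Remark 1.2(b)]{R4}.

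Our second theorem needs none of these hypotheses. Put $\cC_B=\Omega^1_{B/K}/dB$. In \S\ref{S:rings} we attach to each $f\colon R\to B$ a map $K_2(\Phi,R)\to\cC_B$; let $\cC_f$ be the span of its image. We also construct an algebraic central extension $G_f$ of $G(B)$ by the vector group $\cC_B/\cC_f$, and a lift $\hat F\colon G(R)^+\to G_f$ of $F$.

\begin{thm}\label{T:rings}
Let $(\Phi,R)$ be a nice pair and $K$ an algebraically closed field of characteristic zero.
\begin{enumerate}
\item[(i)] Every representation $\rho\colon G(R)^+\to GL_n(K)$ agrees on a subgroup of finite index with $\sigma\circ\hat F$, for some $f\colon R\to B$ with dense image and some morphism $\sigma\colon G_f\to GL_n$.
\item[(ii)] All such $\rho$ have a standard description if and only if $\cC_f=\cC_B$ for every $f\colon R\to B$ with dense image.
\item[(iii)] If $R=\mathcal O[x_1,\dots,x_d]$ with $\mathcal O$ a subring of $\Q$, then $\cC_f=0$ for every $f$, and the condition in {\rm(ii)} holds exactly when $d\leq1$.
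\end{enumerate}
\end{thm}

The use of algebraic rings in this subject is due to Kassabov and Sapir \cite{KS} and Rapinchuk \cite{R1}. They obtain the multiplication from commutator relations, which requires rank at least two. We obtain it in \S\ref{S:alg} from the action of a torus on additive functions; recovering a field from a torus action is an idea that goes back to \cite{BT}. In \S\ref{S:dense} we arrange that $f$ has dense image. In \S\ref{S:graph} we show that the closure of the graph of $\rho$ is a central extension of $G(B)$, and then that its kernel is trivial. As in \cite{R1}, this is done by a density argument for Steinberg symbols. For non-split groups, the dense set comes from a maximal torus through a theorem of Gille \cite{Gi}, recalled in \S\ref{S:iso}. We descend to $k'$ in \S\ref{S:rat} and construct the counterexamples in \S\ref{S:ex}.

\medskip
\noindent{\bf Notations and conventions.} Algebraic groups are smooth and affine, and topological terms refer to the Zariski topology. The algebras $A,B,D$ are commutative and unital. In \S\S\ref{S:iso}--\ref{S:ex}, $G,k,k'$ are as in the Main Theorem, $\Gamma=G(k)^+$, $p=\chr k$, $k_s$ is a separable closure of $k$, and $K$ is an algebraic closure of $k'$. If $A$ is a finite-dimensional $K$-algebra with a ring homomorphism $k\to A$, and $Y$ is a smooth affine $k$-scheme, then $Y(A)$ is viewed as a $K$-variety by restriction of scalars. We freely use the facts that the closure of a group of $k'$-points is a smooth $k'$-group, and that a group generated by closed connected subgroups is closed and connected.

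\section{On isotropic groups}\label{S:iso}

Let $S$ be a maximal $k$-split torus of $G$ and $T\supset S$ a maximal $k$-torus. Let $\Phi$ be the root system of $(G,T)$ over $k_s$, with root subgroups $U_\alpha$. By \cite[7.2]{BT1}, $S$ is a maximal torus of a split reductive subgroup whose roots are the non-multipliable relative roots. Hence the coroot $\lambda$ of the highest relative root is a $k$-cocharacter of $S$. The integers $\langle\alpha,\lambda\rangle$, $\alpha\in\Phi$, lie in $\{0,\pm1,\pm2\}$, and the value $2$ occurs. We need two facts about $\Phi$.
\begin{enumerate}
\item[(R1)] Every root is conjugate under the Weyl group to one with $\langle\alpha,\lambda\rangle>0$. Indeed, the roots of a given length form one orbit and span the ambient space.
\item[(R2)] Unless $\alpha$ is a long root in type $C_n$, $n\geq 1$, there is a root $\beta$ with $\langle\alpha,\beta^\vee\rangle=1$.
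\end{enumerate}

Let $Z$ be the centralizer of $\lambda$, and $U^\pm$ the unipotent radicals of the parabolic subgroups defined by $\pm\lambda$. Multiplication identifies $U^-\times Z\times U^+$ with an open subscheme $\Omega\subset G$, and $\Gamma$ is generated by $U^+(k)$ and $U^-(k)$ \cite[6.2]{BT}.

Let $U_2^\pm$ be the central $k$-subgroup of $U^\pm$ generated by the $U_\alpha$ with $\langle\alpha,\lambda\rangle=\pm2$. Over $k_s$, each of the groups $U_2^\pm$ and $U^\pm/U_2^\pm$ has a unique $T$-equivariant isomorphism onto its Lie algebra whose differential is the identity. By uniqueness this isomorphism is defined over $k$. Thus
$$W_1^\pm=U^\pm(k)/U_2^\pm(k),\qquad W_2^\pm=U_2^\pm(k)$$
are $k$-vector spaces on which $T$ acts linearly, and $\lambda(t)$ acts on $W_i^\pm$ as $t^{\pm i}$. As $k$-varieties, the $U^\pm$ are affine spaces. For a $k$-algebra $B$, the group $U^\pm(B)$ is an extension of $W_1^\pm\otimes_kB$ by $W_2^\pm\otimes_kB$.

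Gille proved that $\Gamma$ is the $R$-equivalence class of the identity in $G(k)$. We use this in the following form.

\begin{thm}[{\cite[Th\'eor\`eme 7.2]{Gi}}]\label{T:Gille}
If $\psi$ is a $k$-rational map from the affine line to $G$, defined at $0$ and $1$, and $\psi(0)=1$, then $\psi(1)\in\Gamma$.
\end{thm}

Put $\Delta=\Gamma\cap T(k)$. Then $\lambda(k^\times)\subset\Delta$. Let $L/k$ be a finite Galois extension splitting $T$, and let
$$\nu\colon Y=R_{L/k}(T_L)\to T$$
be the norm. Over $L$ it becomes the product map $T^{[L:k]}\to T$. The variety $Y$ is the complement of a hypersurface $\{d=0\}$ in the affine $k$-space $L^{\dim T}$, with $d(1)=1$. Joining points of $Y(k)$ to $1$ by lines, we get $\nu(Y(k))\subset\Delta$.

\begin{lemma}\label{L:gen}
Let $A$ be a finite-dimensional $K$-algebra and $f\colon k\to A$ a ring homomorphism.
\begin{enumerate}
\item[(i)] The map $f$ extends to $k_s$. The group $G(A)$ is connected and is generated by $U^\pm(A)$.
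\item[(ii)] If $f(k)$ is dense in $A$, then $F(U^\pm(k))$ is dense in $U^\pm(A)$, and $F(\Delta)$ is dense in $T(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The algebra $A$ is a product of local artinian rings with residue field $K$, so $f$ extends by Hensel's lemma. Then $G_A$ is a simply connected Chevalley group over a semilocal ring. So $G(A)$ is generated by the $U_\alpha(A)$ (see \cite[Lemma 5.1]{R1}; for $SL_2$ use row reduction), and is connected. The subgroup generated by $U^\pm(A)$ is normalized by the nonempty open set $\Omega(A)$, hence is normal. By (R1) it contains every $U_\alpha(A)$.

(ii) The first claim holds because $U^\pm$ is an affine space. Likewise $Y(k)$ has dense image in $Y(A)$. Finally, $\nu\colon Y(A)\to T(A)$ is onto, since $A$ is an $L$-algebra.
\end{proof}

\begin{lemma}\label{L:scal}
Let $W$ be one of the spaces $W_i^\pm$, and let $\mathcal R$ be the subring of $\End_k(W)$ generated by the image of $\Delta$. Then $\mathcal R$ contains all squares of scalars. If $G$ is not special symplectic, it contains all scalars.
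\end{lemma}

\begin{proof}
The action of $\lambda(k^\times)$ gives the squares. If $p\neq2$, every scalar is a difference of two squares. So assume that $p=2$ and that $G$ is not of type $C_n$. Then $\mathcal R$ is an algebra over the infinite field $k^2$.

Let $r\colon T\to GL(W)$ be the action. For large $e$, the map $\Theta=d^{2e}\cdot(r\circ\nu)$ is polynomial, and $\Theta(Y(k))\subset\mathcal R$. Fix $z\in L^{\dim T}$. The polynomial $s\mapsto\Theta(1+sz)$ takes values in $\mathcal R$ for all but finitely many $s\in k^2$. By interpolation, its coefficients lie in $\mathcal R$. Since $d^{2e}$ has zero differential, the coefficient of $s$ is $dr(d\nu(z))$. As $d\nu$ is onto, $\mathcal R$ contains the $k$-subspace $dr(\Lie T)$.

By (R2), every root has nonzero differential. Since $k$ is infinite, this subspace therefore contains an invertible operator $a$. Now $a$ is algebraic over $k^2$, so $a^{-1}\in k^2[a]\subset\mathcal R$. Hence $k=(ka)a^{-1}\subset\mathcal R$.
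\end{proof}

A \emph{normalization} of a root $\alpha$ is a $k_s$-homomorphism $\varphi_\alpha\colon SL_2\to G$ that restricts to $\alpha^\vee$ on the diagonal torus and gives isomorphisms
$$x_\alpha(b)=\varphi_\alpha\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad y_\alpha(b)=\varphi_\alpha\begin{pmatrix}1&0\\b&1\end{pmatrix}$$
of $\G_a$ onto $U_\alpha$ and $U_{-\alpha}$. Any other normalization replaces these by $x_\alpha(cb)$ and $y_\alpha(c^{-1}b)$ for some $c\in k_s^\times$.

Suppose that $G$ has type $C_n$. Choose a long root $\alpha$ with $\langle\alpha,\lambda\rangle>0$, let $k_\alpha\subset L$ be its field of definition, and choose $\varphi_\alpha$ defined over $k_\alpha$. For each $k$-embedding $\tau\colon k_\alpha\to k_s$, normalize $\tau\alpha$ by $\tau(\varphi_\alpha)$. The roots $\tau\alpha$ are long and distinct. They are all positive on $\lambda$, so no two are opposite, and in type $C_n$ this implies that the corresponding copies of $SL_2$ commute. Hence $g\mapsto\prod_\tau\tau(\varphi_\alpha(g))$ is a homomorphism $SL_2(k_\alpha)\to G(k)$. It takes the elementary matrices to
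\begin{equation}\label{E:C}
\mathbf x(u)=\prod_\tau x_{\tau\alpha}(\tau u)\in U^+(k),\qquad \mathbf y(u)=\prod_\tau y_{\tau\alpha}(\tau u)\in U^-(k).
\end{equation}

\section{An algebra associated to a homomorphism of $G(k)^+$}\label{S:alg}

In \S\S\ref{S:alg}--\ref{S:rat} we assume condition (b) of the Main Theorem and fix $\rho\colon\Gamma\to G'(k')$. When a sign is fixed, we omit it from $U^\pm$, $U_2^\pm$ and $W_i^\pm$.

\begin{lemma}\label{L:lin}
Let $\varrho\colon\Gamma\to H(k')$ be a homomorphism to an algebraic $k'$-group, and let $Q_2\subset Q$ be the closures of $\varrho(U_2(k))\subset\varrho(U(k))$. Let $(W,M)$ be either $(W_2,Q_2)$ or $(W_1,Q/Q_2)$, and let $\phi\colon W\to M(k')$ be the induced homomorphism. Then there are a finite-dimensional $k'$-algebra $D$, a ring homomorphism $k\to D$, a closed embedding of $k'$-groups $j\colon M\to\G_a^r$, and a $k'$-linear map $l\colon W\otimes_kD\to (k')^r$ such that
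$$j(\phi(w))=l(w\otimes1)\qquad\text{for all } w\in W.$$
\end{lemma}

\begin{proof}
Since $\phi(W)$ is dense, $M$ is commutative, and is killed by $p$ if $p>0$. The closure $C$ of $\varrho(\Delta)$ acts algebraically on $M$ by conjugation, and $\phi$ is $\Delta$-equivariant.

Let $M_K=M_s\times M_u$ be the Jordan decomposition. The connected group $C^\circ$ acts trivially on the diagonalizable group $M_s$ \cite[8.10]{Bo} and on the finite group $M_u/M_u^\circ$. Subgroups of finite index in $k^\times$ are infinite, so there is $t\in k^\times$ with $t^2\neq1$ and $\varrho(\lambda(t))\in C^\circ$. Then $\lambda(t)$ acts on $W$ by a scalar $c\neq1$, and $\phi((c-1)w)\in M_u^\circ$ for every $w$. Therefore $M_K=M_u^\circ$, and $M_K$ is a vector group \cite[3.4.7]{Sp}.

The additive functions in $k'[M]$ are defined by linear equations, so their formation commutes with extension of the field. They therefore generate the algebra $k'[M]$. The action of $C$ on $k'[M]$ is locally finite. Hence some finite-dimensional $\Delta$-stable space $\Lambda$ of additive functions generates $k'[M]$. A basis of $\Lambda$ gives $j$.

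The space $\Lambda_0=\{\xi\circ\phi:\xi\in\Lambda\}$ consists of additive maps $W\to k'$ and is stable under precomposition with $\Delta$. By additivity, it is stable under the ring $\mathcal R$ of Lemma \ref{L:scal}. If $G$ is not special symplectic, put $\Lambda_1=\Lambda_0$. Otherwise $[k:k^2]<\infty$ by (b), and we let $\Lambda_1$ be the span of the maps $w\mapsto\eta(aw)$, where $\eta\in\Lambda_0$ and $a$ runs over a basis of $k/k^2$ containing $1$. In both cases, $\Lambda_1$ is a finite-dimensional $k'$-space, and the formula $(s\eta)(w)=\eta(sw)$ defines a ring homomorphism $k\to\End_{k'}(\Lambda_1)$.

Let $D$ be the $k'$-algebra generated by its image. For $\eta\in\Lambda_1$, the rule $w\otimes b\mapsto(b\eta)(w)$ is a well-defined $k'$-linear form on $W\otimes_kD$, and it takes $w\otimes1$ to $\eta(w)$. Applying this to the components of $j\circ\phi$ gives $l$.
\end{proof}

\begin{prop}\label{P:inj}
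There are a nonzero finite-dimensional $k'$-algebra $D$ and a ring homomorphism $f\colon k\to D$ with the following property. For each sign, the first projection is injective on the closure of
$$\{(F(u),\rho(u)):u\in U(k)\}\subset U(D_K)\times G'(K),\qquad D_K=D\otimes_{k'}K .$$
\end{prop}

\begin{proof}
The property persists when further factors are added to $D$. So we may treat one sign at a time, and we may make $D$ nonzero by adding a finite extension of $k'$ into which $k$ embeds.

Apply Lemma \ref{L:lin} to $\rho$ and $W_2$, obtaining $k\to D_2$ and the induced map $F_2\colon\Gamma\to G(D_2)$. Put $\varrho=(F_2,\rho)$, and let $Q_2\subset Q$ be the closures attached to $\varrho$. The identity in the lemma extends to $Q_2(K)$ by continuity. It shows that $(1,h)\in Q_2(K)$ only for $h=1$.

Now apply the lemma to $\varrho$ and $W_1$, obtaining $k\to D_1$, and put $D=D_1\times D_2$. Suppose that $(1,1,h)\in U(D_{1,K})\times U(D_{2,K})\times G'(K)$ lies in the closure of the graph. The identity for $D_1$ shows that $(1,h)\in Q(K)$ has trivial image in $Q/Q_2$. So $(1,h)\in Q_2(K)$, and $h=1$.
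\end{proof}

\begin{remark}\label{R:triv}
Suppose that $k$ embeds in no finite extension of $k'$. The proof of Lemma \ref{L:lin} still shows that $M$ is connected and unipotent. If the characteristics differ, then $M=1$: either $M$ is killed by an integer invertible in $k'$, or $W$ is divisible and $M$ has finite exponent. If they agree and $M\neq1$, then $k$ or $k^2\simeq k$ acts on the nonzero space $\Lambda_0$, and so embeds in a finite extension of $k'$. Thus $M=1$ in all cases, and $\rho$ is trivial.
\end{remark}

\section{Passage to a dense ring homomorphism}\label{S:dense}

Fix $D$ and $f$ as in Proposition \ref{P:inj}, and let $A$ be the closure of $f(k)$ in $D_K$. It is a subring, but for $p>0$ it need not be a $K$-subspace. We give it an algebra structure by a direct argument that keeps track of $k'$. For general structure results on algebraic rings in characteristic $p$, see \cite{BR}.

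For a maximal ideal $\m$ of $D$, let $e_\m\in D$ be the corresponding primitive idempotent.

\begin{lemma}\label{L:iota}
Suppose $p>0$. There are integers $n_\m\geq0$ such that the ring homomorphism
$$\iota\colon K\to D_K,\qquad \iota(c)=\sum_\m c^{p^{n_\m}}e_\m,$$
takes values in $A$.
\end{lemma}

\begin{proof}
Let $\chi_1,\dots,\chi_r$ be the $k'$-algebra homomorphisms $D\to K$. Let $e_1,\dots,e_r$ be the corresponding idempotents of $D_K$, and put $f_j=\chi_j\circ f$. Let $n_j$ be the largest $n\geq0$ such that $f_j=f_i^{p^n}$ for some $i$; it exists because $k$ is infinite. Write $f_j=g_j^{p^{n_j}}$, and let $\mathcal G$ be the set of the embeddings $g_j$. By maximality of the $n_j$, the embeddings $g^{p^n}$, for $g\in\mathcal G$ and $n\geq0$, are pairwise distinct. So they are linearly independent over $K$.

For a sufficiently large power $q$ of $p$, we have
$$f(s^q)=\sum_j\bigl(g_j(s)^q\bigr)^{p^{n_j}}e_j\qquad(s\in k).$$
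Every proper closed subgroup of $K^{\mathcal G}$ is annihilated by a nonzero additive polynomial. By linear independence, the points $(g(s)^q)_{g\in\mathcal G}$ are therefore dense in $K^{\mathcal G}$. Hence $A$ contains $\sum_jc^{p^{n_j}}e_j$ for all $c\in K$.

Finally, $\mathrm{Aut}(K/k')$ permutes the $f_j$ and preserves the numbers $n_j$. It is transitive on the $\chi_j$ with a given kernel $\m$. So $n_j$ depends only on $\m$.
\end{proof}

For $m\geq0$, put $\iota_m(c)=\iota(c^{p^m})$ if $p>0$. If $p=0$, put $\iota_m(c)=c\cdot1$; this lies in $A$ because $\Z$ is dense in $K$. Let $A_m$ be the ring $A$, regarded as a $K$-algebra through $\iota_m$.

Any $r$ linearly independent elements of $A_m$ give an injective morphism $K^r\to A$, so $r\leq\dim A$. Thus $A_m$ is finite-dimensional, and the identity map $A_m\to A$ is a bijective morphism of algebraic groups. It follows that $f(k)$ is dense in $A_m$. If $p>0$, a basis of $A_0$ is also a basis of every $A_m$. In these coordinates, the identity map $A_{m+1}\to A_m$ raises each coordinate to the $p$-th power.

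\begin{prop}\label{P:reg}
For all large $m$, there are morphisms of algebraic groups $\sigma_\pm\colon U^\pm(A_m)\to G'(K)$ such that $\sigma_\pm\circ F=\rho$ on $U^\pm(k)$.
\end{prop}

\begin{proof}
Let $\hat U\subset U(A_0)\times G'(K)$ be the closure of the graph of $\rho$ on $U(k)$. The projection $\theta\colon\hat U\to U(A_0)$ is surjective by Lemma \ref{L:gen}(ii). It is injective by Proposition \ref{P:inj}, because $U(A_0)\to U(D_K)$ is an injective morphism. If $p=0$, then $\theta$ is an isomorphism, and we are done.

If $p>0$, then $\theta$ is a purely inseparable isogeny. So for large $m$, every $h\in K[\hat U]$ satisfies $h^{p^m}=P\circ\theta$ for some polynomial $P$ on the affine space $U(A_0)$. In the coordinates $c_i$ of $U(A_m)$, the function $h\circ\theta^{-1}$ equals $P(c_1^{p^m},c_2^{p^m},\dots)^{1/p^m}$, which is a polynomial. Thus $\theta^{-1}$ is regular on $U(A_m)$, and we take its second component.
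\end{proof}

\section{The closure of the graph}\label{S:graph}

In this section we write $A$ for an algebra $A_m$ as in Proposition \ref{P:reg}, and we fix an extension of $f$ to $k_s$. Our goal is the following statement.

\begin{prop}\label{P:glue}
There is a morphism of algebraic $K$-groups $\sigma\colon G(A)\to G'(K)$ with $\sigma\circ F=\rho$ on $\Gamma$.
\end{prop}

For $\gamma\in\Gamma$, put $\hat\gamma=(F(\gamma),\rho(\gamma))\in G(A)\times G'(K)$. Let $E$, $\hat U^\pm$, $\hat Z$, $\hat\Delta$ be the closures of the images of $\Gamma$, $U^\pm(k)$, $\Gamma\cap Z(k)$, $\Delta$ under this map. Let $\pi\colon E\to G(A)$ be the first projection, and $N$ its kernel on $K$-points. We must show that $\pi$ is an isomorphism.

By Lemma \ref{L:gen}(ii), $\hat U^\pm$ is the graph of $\sigma_\pm$, so $\pi$ maps it isomorphically onto $U^\pm(A)$. The subgroup generated by $\hat U^+$ and $\hat U^-$ is closed and connected and contains every $\hat\gamma$, so it equals $E$. By Lemma \ref{L:gen}(i), $\pi$ is onto.

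\begin{lemma}\label{L:central}
The group $N$ is central in $E$. The group $\hat T=\pi^{-1}(T(A))$ is commutative and normalizes $\hat U^\pm$.
\end{lemma}

\begin{proof}
The group $\hat Z$ normalizes $\hat U^\pm$, on which $\pi$ is injective. So $N\cap\hat Z$ centralizes $\hat U^\pm$ and is central in $E$.

The elements $\hat\gamma$ in the open set $\pi^{-1}(\Omega(A))$ are dense in $E$. For these, $\gamma$ lies in
$$\Gamma\cap\Omega(k)=U^-(k)\,(\Gamma\cap Z(k))\,U^+(k).$$
So the constructible set $\hat U^-\hat Z\hat U^+$ is dense in $E$, and it meets each of its translates. Given $n\in N$, we can thus write $nu_-zu_+=u'_-z'u'_+$ with $u_\pm,u'_\pm\in\hat U^\pm$ and $z,z'\in\hat Z$. Applying $\pi$ and using uniqueness of the decomposition in $\Omega(A)$, we find $u'_\pm=u_\pm$. Then $u_-^{-1}nu_-=z'z^{-1}\in N\cap\hat Z$, so $n$ is central.

By Lemma \ref{L:gen}(ii), $\pi(\hat\Delta)=T(A)$. Hence $\hat T=N\hat\Delta$, and the second assertion follows.
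\end{proof}

The rest of the section adapts Steinberg's analysis of central extensions \cite[\S\S6--7]{Stb}; compare \cite[\S5.1]{CGP} and \cite[\S3]{R4}. We give full arguments, since we need rank one and all characteristics.

\begin{lemma}\label{L:lift}
{\rm(i)} For each $\alpha\in\Phi$ there is a unique $\hat T$-equivariant homomorphism $s_\alpha\colon U_\alpha(A)\to E$ with $\pi\circ s_\alpha=\mathrm{id}$. It is regular, and its image $\hat U_\alpha$ lies in $\hat U^\pm$ if $\pm\langle\alpha,\lambda\rangle>0$.

{\rm(ii)} If $n\in E$ lifts a representative in $G(k_s)$ of a Weyl group element $w$, then conjugation by $n$ carries $s_\alpha$ to $s_{w\alpha}$.

{\rm(iii)} For any positive system in $\Phi$, the map $\pi$ is injective on the group generated by the $\hat U_\alpha$ with $\alpha$ positive.
\end{lemma}

\begin{proof}
Two sections as in (i) differ by a homomorphism $\chi\colon A\to N$ with $\chi(c^2b)=\chi(b)$ for all $c\in K^\times$. Taking $c^2\neq1$ shows that $\chi$ is trivial. If $\langle\alpha,\lambda\rangle\neq0$, a section is obtained by restricting $U^\pm(A)\to\hat U^\pm$. Conjugation by an element $n$ as in (ii) preserves $\hat T$, so it carries a regular equivariant section for $\alpha$ to one for $w\alpha$. With (R1), this proves (i) and (ii).

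For (iii), choose a cocharacter $\eta$ of $T$ over $k_s$ that is positive on the positive roots. For $c\in K^\times$, conjugation by a lift of $\eta(c)$ takes a product $v=\prod_i s_{\alpha_i}(x_{\alpha_i}(b_i))$, with all $\alpha_i$ positive, to
$$v(c)=\prod_is_{\alpha_i}\bigl(x_{\alpha_i}(c^{\langle\alpha_i,\eta\rangle}b_i)\bigr).$$
The right side is regular for $c\in K$ and equals $1$ at $c=0$. If $v\in N$, then $v(c)=v$ for all $c\neq0$, so $v=1$.
\end{proof}

Given a normalization of $\alpha$, put $\hat x_\alpha=s_\alpha\circ x_\alpha$ and $\hat y_\alpha=s_{-\alpha}\circ y_\alpha$. For $u\in A^\times$, put
$$\hat w_\alpha(u)=\hat x_\alpha(u)\hat y_\alpha(-u^{-1})\hat x_\alpha(u),\qquad \hat h_\alpha(u)=\hat w_\alpha(u)\hat w_\alpha(1)^{-1}.$$
These maps are regular, $\hat w_\alpha(u)^{-1}=\hat w_\alpha(-u)$, and $\pi(\hat h_\alpha(u))=\alpha^\vee(u)$.

\begin{lemma}\label{L:symbol}
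For every root $\alpha$, the map $\hat h_\alpha\colon A^\times\to\hat T$ is a homomorphism.
\end{lemma}

\begin{proof}
Let $t\in\hat T$ and $a=\alpha(\pi(t))$. Then $t\hat w_\alpha(u)t^{-1}=\hat w_\alpha(au)$. Since $\hat T$ is commutative,
$$\hat h_\alpha(u)=t\hat h_\alpha(u)t^{-1}=\hat h_\alpha(au)\hat h_\alpha(a)^{-1}.$$
This proves the lemma whenever $\alpha(T(A))=A^\times$. That equality holds if $p\neq2$, since every unit of $A$ is then a square. It also holds for the roots covered by (R2).

There remain the long roots of a special symplectic group. A change of normalization replaces $\hat h_\alpha(u)$ by $\hat h_\alpha(cu)\hat h_\alpha(c)^{-1}$, so it does not affect the assertion. By Lemma \ref{L:lift}(ii), it suffices to treat the root $\alpha$ used in \eqref{E:C}.

For distinct $\tau$ and $\tau'$, the groups $\hat U_{\pm\tau\alpha}$ and $\hat U_{\pm\tau'\alpha}$ commute. Indeed, their images in $G(A)$ commute, and any two non-opposite roots lie in a common positive system, so Lemma \ref{L:lift}(iii) applies. For $u\in k_\alpha^\times$, put $\mathbf w(u)=\mathbf x(u)\mathbf y(-u^{-1})\mathbf x(u)$. The element $\mathbf w(u)\mathbf w(1)^{-1}\in\Gamma$ is multiplicative in $u$, being the image of $\mathrm{diag}(u,u^{-1})$. Its image in $E$ is
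$$\prod_\tau\hat h_{\tau\alpha}(f(\tau u)).$$
The points $(f(\tau u))_\tau$, $u\in k_\alpha$, are dense in $A^{[k_\alpha:k]}$: by separability, they form the image of $f(k)^{[k_\alpha:k]}$ under an invertible $A$-linear map. So the regular map $(u_\tau)\mapsto\prod_\tau\hat h_{\tau\alpha}(u_\tau)$ is a homomorphism on all of $(A^\times)^{[k_\alpha:k]}$. Now set $u_\tau=1$ whenever $\tau\alpha\neq\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:glue}]
Fix a positive system in $\Phi$. Let $\hat V^+$ and $\hat V^-$ be generated by the $\hat U_\alpha$ with $\alpha$ positive and negative, respectively. Let $T'\subset\hat T$ be the product of the groups $\hat h_\alpha(A^\times)$ over the simple roots. The simple coroots form a basis of the cocharacter lattice, so Lemmas \ref{L:central} and \ref{L:symbol} show that $T'$ is a group which $\pi$ maps bijectively onto $T(A)$. By Lemma \ref{L:lift}(iii), $\pi$ maps the constructible set
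$$X=\hat V^-T'\hat V^+$$
bijectively onto the big cell of the Chevalley group $G(A)$.

We claim that $X$ is dense in $E$. Its closure $\bar X$ is stable under left multiplication by $\hat V^-$. Let $\alpha$ be simple, and omit the subscript $\alpha$. Let $a\in A$ and $b\in A^\times$, put $u=-b^{-1}$, and suppose that $v=u-a$ is a unit. These conditions define a dense open set of pairs $(a,b)$. By the definition of $\hat w$,
$$\hat y(b)=\hat x(-u)\hat w(u)\hat x(-u),\qquad \hat x(-v)=\hat y(-v^{-1})\hat x(v)\hat w(v)^{-1}.$$
Since $\hat w(v)^{-1}\hat w(u)=\hat h(-v)\hat h(-u)^{-1}$, we obtain
\begin{equation}\label{E:rank1}
\hat x(a)\hat y(b)=\hat y(-v^{-1})\,\hat x(v)\,\hat h(-v)\hat h(-u)^{-1}\,\hat x(-u)\in\hat U_{-\alpha}T'\hat U_\alpha .
\end{equation}
Let $\hat V'$ be generated by the $\hat U_\beta$ with $\beta$ negative and $\beta\neq-\alpha$. Apply Lemma \ref{L:lift}(iii) to the system of negative roots and to its reflection in $\alpha$. It shows that $\hat V^-=\hat V'\hat U_{-\alpha}$ and that $\hat U_\alpha$ normalizes $\hat V'$. By \eqref{E:rank1} and continuity, $\hat U_\alpha\bar X\subset\bar X$.

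The group generated by $\hat V^-$ and these $\hat U_\alpha$ contains the $\hat w_\alpha(1)$ for all simple $\alpha$. By Lemma \ref{L:lift}(ii), it contains every $\hat U_\beta$. So it contains $\hat U^\pm$ and equals $E$. Thus $\bar X=E$, as claimed.

For $n\in N$, the sets $nX$ and $X$ now meet, and injectivity of $\pi$ on $X$ forces $n=1$. So $\pi$ is bijective. In the usual coordinates on the big cell, $\pi^{-1}$ is a product of the regular maps $s_\beta$ and $\hat h_\alpha$. A homomorphism that is regular on a nonempty open set is regular everywhere, by translation. We take $\sigma$ to be the second component of $\pi^{-1}$.
\end{proof}

\section{Rationality}\label{S:rat}

If $k'=K$, then Proposition \ref{P:glue} is already a standard description in which $f$ has dense image. For general $k'$, we return to the notation of \S\ref{S:dense}. Choose $m\geq1$ such that $\sigma$ exists and is regular on $G(A_{m-1})$. It is then regular on $G(A_m)$ as well. Since $\iota_m$ is defined over $k'$, we may put
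$$B=\text{the $\iota_m(k')$-span of $f(k)$ in $D$}.$$
This is a subring of $D\cap A$, which we regard as a $k'$-algebra through $\iota_m$.

\begin{lemma}
The $k'$-algebra $B$ is finite-dimensional.
\end{lemma}

\begin{proof}
If $k'$ is $F$-finite, then $D$ itself is finite-dimensional over $\iota_m(k')$, as one sees on each factor $e_\m D$. Otherwise $p>0$, and $k$ is $F$-finite by (b). Let $q$ be a power of $p$ with $q\geq p^{m+n_\m}$ for all $\m$. Choose a $k'$-basis $b_1,\dots,b_r$ of $D$ with each $b_i$ in a single factor. For $c_i\in k'$, the element $(\sum c_ib_i)^q=\sum c_i^qb_i^q$ lies in the $\iota_m(k')$-span of the $b_i^q$. So $f(k^q)$ spans a finite-dimensional space. As $[k:k^q]<\infty$, so does $f(k)$.
\end{proof}

\begin{lemma}\label{L:cochar}
For $j\in\{m-1,m\}$, the cocharacter $\mu_j(c)=\sigma(\lambda(\iota_j(c)))$ of $G'_K$ is defined over $k'$.
\end{lemma}

\begin{proof}
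Let $P$ be the closure of $\{(f(t),\rho(\lambda(t))):t\in k^\times\}$ in $R_{D/k'}(\G_m)\times G'$. It is a $k'$-group. Since $f(k^\times)$ is dense in $A_j^\times$,
$$P(K)=\{(a,\sigma(\lambda(a))):a\in A_j^\times\}.$$
Thus $P$ is connected and commutative, and its first projection is injective on $K$-points. The cocharacter $(\iota_j,\mu_j)$ factors through the unique maximal torus of $P_K$, which is defined over $k'$ \cite[18.2]{Bo}. So it is defined over the separable closure of $k'$. Its Galois conjugates all have first component $\iota_j$, hence they coincide.
\end{proof}

\begin{proof}[Proof of the implication {\rm(b)}$\Rightarrow${\rm(a)} of the Main Theorem]
We first show that $\sigma(U^\pm(B))\subset G'(k')$. We treat $U=U^+$; for $U^-$ one inverts $\lambda$. Let
$$\Sigma=\{u\in U(A):\sigma(u)\in G'(k')\}.$$
This group contains $F(U(k))$. By Lemma \ref{L:cochar}, it is normalized by $\lambda(\iota_j(c))$ for $c\in(k')^\times$ and $j\in\{m-1,m\}$. So it contains $w\otimes\iota_j(c)^2$ for all $w\in W_2$.

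If $p=2$, then $\iota_m(c)=\iota_{m-1}(c)^2$. Otherwise every $c\in k'$ is a difference of two squares. In both cases, $\Sigma$ contains all the elements $w\otimes\iota_m(c)$, and these generate $U_2(B)$. Similarly, the image of $\Sigma\cap U(B)$ in $W_1\otimes_kB$ contains all $w\otimes\iota_m(c)$ with $w\in W_1$, so it is the whole group. Hence $U(B)\subset\Sigma$.

The inclusion $B\subset A_m$ extends to a $K$-algebra homomorphism $B_K\to A_m$. Composing with $\sigma$ gives a $K$-morphism
$$(R_{B/k'}(G_B))_K\to G'_K,$$
which takes $F(\gamma)$ to $\rho(\gamma)$ for $\gamma\in\Gamma$. As $k'$ is infinite, $U^\pm(B)$ is dense in $U^\pm(B_K)$. By Lemma \ref{L:gen}(i), these two groups generate a dense subgroup of $G(B_K)$. So our morphism takes a dense set of $k'$-points to $k'$-points, and is therefore defined over $k'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:main}]
Write $G=\prod R_{k_i/k}(G_i)$, with $k_i/k$ finite separable and $G_i$ absolutely almost simple. Then $G(k)^+=\prod G_i(k_i)^+$, and the $k_i$ are $F$-finite. Consider the factors $G_i(k_i)^+$ on which $\rho$ is nontrivial. By Remark \ref{R:triv} and the implication just proved, each has a standard description $(B_i,f_i,\sigma_i)$ whose target is the closure of its image. These closures commute.

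Put $B=\prod B_i$ and $f=(f_i|_k)$. Let $\sigma$ be the product of the $\sigma_i$, each composed with $G(B)\to G_i(k_i\otimes_kB_i)\to G_i(B_i)$. Then $\rho=\sigma\circ F$ on the normal subgroup $G(k)^+$. For $g\in G(k)$, the elements $\rho(g)$ and $\sigma(F(g))$ induce the same conjugation on the dense group $\rho(G(k)^+)$. So $\chi(g)=\rho(g)\sigma(F(g))^{-1}$ is central, and consequently $\chi$ is a homomorphism.
\end{proof}

\section{Homomorphisms without a standard description}\label{S:ex}

Suppose that (b) fails. Then $p>0$ and $k$ has an infinite $p$-basis; fix distinct elements $t_1,t_2,\dots$ of it. Moreover, either $G$ is special symplectic, or $k'$ is not $F$-finite. The next two propositions therefore complete the proof of the Main Theorem.

Both use the following observation. Let $k''/k'$ be finite, let $G''$ be a $k''$-group, and view $\rho\colon\Gamma\to G''(k'')$ as a homomorphism to the $k'$-points of $G'=R_{k''/k'}(G'')$. A standard description of the latter gives, by adjunction, a $k''$-morphism
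\begin{equation}\label{E:adj}
\sigma''\colon(R_{B/k'}(G_B))_{k''}\to G''\quad\text{with}\quad\sigma''\circ F=\rho .
\end{equation}

The first construction rests on the classical relation between symplectic groups and quadratic forms in characteristic $2$.

\begin{prop}\label{P:ex1}
If $G$ is special symplectic and $k$ is not $F$-finite, then {\rm(a)} fails.
\end{prop}

\begin{proof}
We have $G_L=Sp(V)$. Choose a symplectic basis $e_{\pm1},\dots,e_{\pm n}$ of $T$-weight vectors, and put $q(v)=\sum_{i>0}v_iv_{-i}$. The polar form of $q$ is the symplectic form. We may number the basis so that the elements \eqref{E:C} satisfy
$$\mathbf x(s)e_{-1}=e_{-1}+as\,e_1\qquad(s\in k)$$
for some $a\in L^\times$.

A $2$-basis of $k$ is also one of $L$, so its square-free monomials form a basis of $L$ over $L^2$. Let $\ell\colon L\to L^2$ be the $L^2$-linear map equal to $1$ on the monomials $t_{2i-1}t_{2i}$, and to $0$ on all the others. Put $\eta(v)=\ell(a^{-1}q(v))$.

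For $g\in G(L)$, the form $q(gv)-q(v)$ has zero polar form, so it equals $\sum_iq(ge_i)v_i^2$. Hence
\begin{equation}\label{E:eta}
\eta(gv)=\eta(v)+\sum_i\ell(a^{-1}q(ge_i))\,v_i^2 .
\end{equation}
The $L$-span of $\eta$ and the functions $v_i^2$ is therefore stable under $G(L)$. Embed $L$ in a finite extension $k''$ of $k'$, and let $\rho\colon\Gamma\to GL_{2n+1}(k'')$ be the representation on the dual of this span. The function $g\mapsto\eta(ge_{-1})$ is a matrix coefficient of $\rho$, and its value at $\mathbf x(s)$ is $\ell(s)$.

Now $s\mapsto\mathbf x(s)$ is a $k$-morphism $\G_a\to G$. So \eqref{E:adj} would give a polynomial $P$ on $B$, with coefficients in $k''$, such that $\ell(s)=P(f(s))$ for $s\in k$. The functions $s\mapsto\ell(ts)=P(f(t)f(s))$, for $t\in k$, would then be polynomials of bounded degree in $f(s)$. They would thus span a finite-dimensional space. This contradicts $\ell(t_{2i-1}t_{2j})=\delta_{ij}$.
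\end{proof}

The second construction uses the Frobenius-twisted dual numbers of \cite[Example 2.17]{R1}.

\begin{prop}
If $G$ is not special symplectic and neither $k$ nor $k'$ is $F$-finite, then {\rm(a)} fails.
\end{prop}

\begin{proof}
Embed $k$ in a finite extension $k''$ of $k'$. Then $k''$ is not $F$-finite, so it contains elements $c_1,c_2,\dots$ that are linearly independent over $(k'')^p$. Regard $k''$ as a $k$-module through $s\mapsto s^p$. A derivation may be prescribed freely on a $p$-basis, so there is a derivation $\delta$ of $k$ into this module with $\delta(t_i)=c_i$. Then
$$\psi\colon k\to k''[\varepsilon],\qquad\psi(s)=s^p+\delta(s)\varepsilon,\qquad\varepsilon^2=0,$$
is a ring homomorphism. Fix a closed embedding $G\subset GL_r$. Let $\mathrm{Fr}$ raise matrix entries to the $p$-th power, and put
$$G''=\{(g,h)\in GL_r\times R_{k''[\varepsilon]/k''}(GL_r): h\equiv\mathrm{Fr}(g)\bmod\varepsilon\}.$$
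Define $\rho\colon\Gamma\to G''(k'')$ by $\rho(g)=(g,\psi(g))$.

Suppose that \eqref{E:adj} holds, and let $\tau$ be the second component of $\sigma''$. Since $\mathrm{Fr}$ has zero differential, $d\tau$ takes values in the commutative Lie algebra $\varepsilon\,\mathfrak{gl}_r$. On the other hand, $\Lie G$ is perfect. Indeed, every root has nonzero differential, by (R2) if $p=2$, and the brackets of opposite root vectors span $\Lie T$. So $\Lie G\otimes_kB$ is perfect, and $d\tau=0$. As $\tau$ is a homomorphism, its differential vanishes at every point.

Let $x\colon\G_a\to U_2^+$ be a linear embedding. The coordinates of $b\mapsto\tau(x(b))$ are polynomials on $B$ with zero partial derivatives. They are therefore polynomials over $k''$ in the $p$-th powers of the coordinates of $b$. Since $x$ is a closed embedding, $s$ is a polynomial in the entries of $x(s)$. So $\psi(s)$ is a polynomial over $k''[\varepsilon]$ in the entries of $\psi(x(s))=\tau(x(f(s)))$.

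It follows that $\delta(s)$ is a fixed polynomial over $k''$ in the $p$-th powers of the coordinates of $f(s)$. Thus $\delta(k)$ lies in the $(k'')^p$-span of finitely many coefficients, contrary to the choice of the $c_i$.
\end{proof}

\begin{remark}\label{R:insep}
Inseparable algebras account for some homomorphisms that do not look algebraic. Let $[k:k^2]=2$ and $G=Sp_{2n}$, and let $\ell\colon k\to k^2$ be a nonzero $k^2$-linear map. Formula \eqref{E:eta}, with $a=1$, gives a representation with entries in $k^2$. Taking square roots of the entries, we get a representation over $k$ whose nonconstant entries are $g_{ij}$ and $\sqrt{\ell(q(ge_i))}$. It has a standard description with $B=k^{1/2}$ and $f(s)=\sqrt s$, because $b\mapsto b^2$ is a polynomial map $B\to k$ and $b\mapsto\sqrt{\ell(b^2)}$ is $k$-linear.
\end{remark}

\section{Chevalley groups over commutative rings}\label{S:rings}

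We now use the notation of Theorem \ref{T:rings}. Let $\g=\Lie G_K$. Let $\St(\Phi,R)$ be the Steinberg group, with generators $\tilde x_\alpha(r)$, and let $K_2(\Phi,R)$ be the kernel of $\St(\Phi,R)\to G(R)^+$. For nice pairs, the Steinberg group is perfect \cite[Corollary 4.4]{St}.

Let $B$ be a finite-dimensional $K$-algebra. By Kassel's theorem \cite{Ka}, the universal central extension of the $K$-Lie algebra $\g\otimes B$ is $(\g\otimes B)\oplus\cC_B$, with cocycle
$$(X\otimes a,\,Y\otimes b)\mapsto(X,Y)\,a\,db$$
for any nonzero invariant form on $\g$. This Lie algebra is perfect and finite-dimensional. So it has the form $\mathfrak s\ltimes\mathfrak n$, where $\mathfrak s$ is semisimple and $\mathfrak n$ acts nilpotently in every finite-dimensional representation.

Let $\hat G(B)$ be the semidirect product of the simply connected group of $\mathfrak s$ and the unipotent group of $\mathfrak n$. Every homomorphism from its Lie algebra to that of an algebraic group integrates uniquely. The group $G(B)$ arises in the same way from $\g\otimes B$ \cite[Proposition 6.5]{R1}. Thus $\hat G(B)$ is a perfect central extension of $G(B)$ by the vector group $\cC_B$.

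Let $X_\alpha$ be the root vectors of a Chevalley basis. For each positive system, the cocycle vanishes on the span of the $X_\alpha\otimes B$ with $\alpha$ positive. So the elements $\exp(X_\alpha\otimes b)$ satisfy the Steinberg relations and define a homomorphism
$$s_B\colon\St(\Phi,B)\to\hat G(B).$$
It is onto, since $\hat G(B)$ is perfect and the image surjects onto $G(B)$.

For $f\colon R\to B$, let $s_f\colon\St(\Phi,R)\to\hat G(B)$ be the induced map. It takes $K_2(\Phi,R)$ into $\cC_B$. We define $\cC_f$ to be the span of $s_f(K_2(\Phi,R))$, and put $G_f=\hat G(B)/\cC_f$. Then $s_f$ induces $\hat F\colon G(R)^+\to G_f$. If $f$ has dense image, so does $\hat F$.

\begin{proof}[Proof of Theorem \ref{T:rings}]
(i) We use the following results of \cite[Proposition 2.14, Theorem 3.1, and 4.2--4.6]{R1}. There are a finite-dimensional $K$-algebra $B$, a finite ring $B_0$, a ring homomorphism $(f,f_0)\colon R\to B\times B_0$ with dense image, and a homomorphism
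$$\tau\colon\St(\Phi,B)\times\St(\Phi,B_0)\to GL_n(K)$$
whose pullback to $\St(\Phi,R)$ is the pullback of $\rho$. The maps $b\mapsto\tau(\tilde x_\alpha(b))$ are regular on $B$, the group $\St(\Phi,B_0)$ is finite, and $K_2(\Phi,B)$ is central.

Let $E$ be the image of $\St(\Phi,B)$ in $G(B)\times GL_n(K)$. It is generated by closed connected subgroups, so it is an algebraic group, and it is a central extension of $G(B)$. Universality of the Lie algebra extension gives a morphism $\theta\colon\hat G(B)\to E$ over $G(B)$. The map $\theta\circ s_B$ and the natural map $\St(\Phi,B)\to E$ agree modulo the center, so they are equal because $\St(\Phi,B)$ is perfect. The second component $\hat\sigma$ of $\theta$ therefore satisfies $\hat\sigma\circ s_B=\tau$ on $\St(\Phi,B)$.

For $z\in K_2(\Phi,R)$, the element $\hat\sigma(s_f(z))$ lies in the finite group $\tau(\St(\Phi,B_0))$. It is also unipotent, hence trivial. The kernel of $\hat\sigma$ on $\cC_B$ is a subspace, so $\hat\sigma$ descends to $\sigma\colon G_f\to GL_n$. The identity $\rho=\sigma\circ\hat F$ holds on the image of the kernel of $\St(\Phi,R)\to\St(\Phi,B_0)$, which has finite index.

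(ii) If $\cC_f=\cC_B$, then $G_f=G(B)$. So the condition is sufficient, by (i). Conversely, suppose that $f$ has dense image and $\cC_f\neq\cC_B$. Let $\rho$ be $\hat F$ followed by a faithful representation of $G_f$. Every subgroup of finite index in $G(R)^+$ has dense image in the connected group $G_f$. A standard description of $\rho$ would thus make $G_f$ a quotient of some $G(B')$. The ideals of $\g\otimes B'$ are the $\g\otimes I$ with $I$ an ideal of $B'$, so all its quotients have trivial center. But the center of $\Lie G_f$ contains $\cC_B/\cC_f\neq0$.

(iii) Fix a faithful representation $G\to SL_r$ over $\Z$, with a basis of weight vectors, so that $G(R)^+$ maps into the stable elementary group $E(R)$. Use the trace form to define the cocycles for $\g$ and for all $\mathfrak{sl}_n$, $n\geq r$. We obtain homomorphisms
$$\hat G(B)\to\widehat{SL}_r(B)\to\widehat{SL}_{r+1}(B)\to\cdots$$
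which are the identity on $\cC_B$. Their limit $\widehat{SL}(B)$ is a central extension of $SL(B)$ by $\cC_B$.

The universal central extension of $E(R)$ has kernel $K_2(R)$ \cite[\S5]{Mi}. By homotopy invariance \cite{Qu}, $K_2(R)=K_2(\mathcal O)$. This group is torsion, by the localization sequence and the finiteness of $K_2(\Z)$. Since $\cC_B$ is torsion-free, the map $E(R)\to SL(B)$ lifts to $\widehat{SL}(B)$. This lift and $s_f$ give two homomorphisms $\St(\Phi,R)\to\widehat{SL}(B)$ that agree modulo the center. They are equal because $\St(\Phi,R)$ is perfect. Hence $s_f$ kills $K_2(\Phi,R)$, and $\cC_f=0$.

If $d\leq1$ and $f$ has dense image, then $B$ is a quotient of $K[x]$, so $\cC_B=0$; this case is already in \cite{R4}. If $d\geq2$, then $R$ maps with dense image to $B=K[x,y]/(x,y)^2$. Here $\Omega^1_{B/K}$ has the basis $dx$, $dy$, $x\,dy$, so $\cC_B\neq0$.
\end{proof}

For this last algebra, $\hat G(B)$ is the Heisenberg-type extension written down in \cite[Remark 3.2(b)]{R4}. Taking $G=SL_n$ with $n\geq3$, we see that $SL_n(\Z[x,y])$, which equals its elementary subgroup \cite{Su}, has a representation with no standard description.

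\end{document}
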